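\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{algorithmic}
\usepackage[ruled]{algorithm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\let\eps=\varepsilon
\let\le=\leqslant
\let\ge=\geqslant
\def\O{\mathcal{O}}
\def\tO{\widetilde{\mathcal{O}}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\one{\mathbf{1}}

\begin{document}
\title{Basis enrichment methods for sparse Fourier transforms in higher dimensions: optimal sampling and subquadratic complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the recovery of the $k$ dominant Fourier coefficients of an arbitrary function on a $d$--dimensional grid with $N$ points.
Our algorithms enlarge a trial basis by frequencies detected in the residual, and update all coefficients by a Galerkin correction.
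We prove that $\O(k\log N)$ uniformly random samples give the $\ell_\infty/\ell_2$ guarantee, with a constant independent of the dimension, the mode sizes and the signal--to--noise ratio.
This removes the factor $\log k$ from the bound of Nakos, Song and Wang.
With adaptive samples, the same guarantee and the same order of samples are reached in $k^{1.63}$ operations, up to logarithmic factors.
Earlier dimension--independent methods were almost quadratic in $k$ without noise and cubic with noise.
We also prove that $\Omega(k\log(N/k))$ samples are necessary even for adaptive algorithms, so both methods are sample--optimal for $k\le N^{1-\delta}$, with any fixed $\delta>0$.
\end{abstract}

\section{Introduction}
The fast Fourier transform (FFT) of a function on an $n_1\times\ldots\times n_d$ grid reads all $N=n_1\ldots n_d$ values and takes $\O(N\log N)$ operations, whatever the dimension.
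When only the $k$ largest coefficients are of interest, far fewer values should be enough.
The \emph{sparse Fourier transform} problem asks for these coefficients with an error controlled by the $\ell_2$--norm of the remaining ones, about which nothing is assumed.
An algorithm is judged by the number of samples it reads and the number of operations it performs.

The first sublinear algorithms are due to Goldreich and Levin~\cite{GL} and Kushilevitz and Mansour~\cite{KM} for the Boolean cube, and were extended to finite abelian groups in~\cite{AGS}.
In one dimension the problem is well understood: the time $\O(k\log N\log(N/k))$ was reached in~\cite{HIKP}, and $\O(k\log N)$ samples with nearly linear time in~\cite{K17}.
These methods isolate frequencies by filters, whose cost grows exponentially with $d$.
Thus Indyk and Kapralov~\cite{IK} need $2^{\O(d\log d)}k\log N$ samples, and the sublinear method of~\cite{K16} needs $2^{\O(d^2)}k\log N\log\log N$.
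Two questions arise if we ask for the same indifference to the dimension that the FFT has.

The first question is whether $\O(k\log N)$ samples suffice on every grid.
For exactly sparse spectra this is classical~\cite{CRT}, but the known stable versions measure the tail in the $\ell_1$--norm~\cite{CP}.
The restricted isometry property cannot give the answer, since on the Boolean cube it requires $\Omega(k\log k\log(N/k))$ random samples~\cite{BLLMR}.
The best dimension--independent bound known to us is $\O(k\log k\log N)$, proved by Nakos, Song and Wang~\cite{NSW}.
The lower bound for adaptive algorithms is $\Omega(k\log(N/k)/\log\log N)$, see~\cite{HIKP}.
A similar logarithmic gap in matrix completion was closed only recently~\cite{Hariri,Yan}.

The second question is how fast a dimension--independent algorithm can be.
The difficult case is that of composite mode sizes, such as powers of two.
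Kapralov, Velingker and Zandieh~\cite{KVZ} obtained cubic time in $k$ for exactly sparse spectra.
Bringmann et al.~\cite{BKM} reduced it to almost quadratic, and gave a cubic algorithm for the case when the leading coefficients dominate the noise.
They also proved a conditional quadratic lower bound for the evaluation of a sparse polynomial at arbitrary points, on which their approach relies.
Whether the transform itself admits subquadratic time was left open.

We approach both questions with an idea that Dolgov and Savostyanov~\cite{DS} developed for linear systems in the tensor train format.
In their methods a cheap approximation of the residual serves to \emph{enrich the basis}, while the coefficients are found from the reduced (Galerkin) problem.
The approximation may be crude, because superfluous basis vectors cannot make the trial space worse.
For sparse vectors, the alternation of selection and least squares is familiar from orthogonal matching pursuit and CoSaMP~\cite{Zhang,NT}, whose analysis rests on the restricted isometry property.
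We use the separation of the two tasks to give them different samples.

The methods of~\cite{IK,NSW} lower a threshold $\nu$ step by step, and leave an error of order $\nu$ in each coefficient found so far.
The residual then has norm $\nu\sqrt k$, and every step needs $k\log N$ samples.
With a Galerkin correction, the residual is governed by the coefficients which are not yet in the basis.
Each of them is expensive only while the threshold is close to it, and we show that all enrichment steps \emph{together} need $\O(k\log N)$ samples.
All corrections can share one further sample of this size.
To obtain sublinear time, we approximate the residual by a sweep over the modes and place the samples on sumsets, where the evaluation reduces to matrix multiplication.

In summary, for every grid we obtain (1) a nonadaptive algorithm with $\O(k\log N)$ samples (Theorem~\ref{thm:main1}), (2) an adaptive algorithm with $\O(k\log N)$ samples and subquadratic time (Theorem~\ref{thm:main2}), and (3) the lower bound $\Omega(k\log(N/k))$ for all algorithms (Theorem~\ref{thm:low}).
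Table~\ref{tab} compares them with earlier work.

\begin{table}[t]
\begin{center}\small
\begin{tabular}{l|c|c|l}
Method & Samples & Operations & Restriction\\\hline
\cite{K17} & $k\log N$ & $\tO(k)$ & $d=1$\\
\cite{IK} & $2^{\O(d\log d)}k\log N$ & $\tO(N)$ for fixed $d$ & \\
\cite{K16} & $2^{\O(d^2)}k\log N\log\log N$ & $2^{\O(d^2)}k\log^{d+3}N$ & \\
\cite{NSW} & $k\log k\log N$ & $\tO(N)$ & \\
\cite{BKM} & almost quadratic in $k$ & almost quadratic in $k$ & no noise\\
\cite{BKM} & almost quadratic in $k$ & $\tO(k^3)$ & small noise\\\hline
Theorem~\ref{thm:main1} & $k\log N$ & $\tO(N)$ & \\
Theorem~\ref{thm:main2} & $k\log N$ & $\tO(k^{1.63})$ &
\end{tabular}
\end{center}
\caption{Sparse Fourier transforms for a signal--to--noise ratio polynomial in $N$. The symbol $\tO$ hides a power of $\log N$.}\label{tab}
\end{table}

\vskip 5mm
Section~\ref{sec:def} states the problem and the known results that we use.

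Section~\ref{sec:enr} develops the enrichment method and answers the first question.

Section~\ref{sec:fast} constructs the fast approximation of the residual, first for one block of samples, then for one group of modes, and then for the whole grid. This answers the second question.

Section~\ref{sec:low} contains the lower bound.

\section{Fourier notation and definitions}\label{sec:def}
Let $G=\Z_{n_1}\times\ldots\times\Z_{n_d}$ with arbitrary $n_l\ge2$, and let $N=|G|$.
Logarithms are binary, so $d\le\log N$.
For a frequency $\xi\in G$, a vector $c\in\C^G$ and a function $g$ on $G$ we write
\[
\chi_\xi(t)=\exp\Bigl(2\pi\mathrm i\sum_l\frac{\xi_lt_l}{n_l}\Bigr),\qquad
Fc=\sum_\xi c_\xi\chi_\xi,\qquad
\hat g(\xi)=\E_t\,g(t)\overline{\chi_\xi(t)},
\]
where $t$ is uniform in $G$.
The symbol $\|\cdot\|$ denotes the $\ell_2$--norm of a vector and the spectral norm of a matrix, so that $\E_t|Fc(t)|^2=\|c\|^2$.
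The vector $c_S$ agrees with $c$ on the set $S$ and vanishes on its complement $S^c$.

We are given $1\le k\le N$, an accuracy parameter $R\ge2$, and access to the values (\emph{samples}) of $f=Fx$ for a fixed unknown $x\in\C^G$.
The task is to find $\tilde x$ with $\O(k)$ nonzero entries and the \emph{$\ell_\infty/\ell_2$ guarantee}
\begin{equation}\label{eq:goal}
\|x-\tilde x\|_\infty\le\frac{\sigma}{\sqrt k},\qquad
\sigma=\sigma_k(x)+\frac{\|x\|}{R},\qquad
\sigma_k(x)=\min_{|S|\le k}\|x_{S^c}\|.
\end{equation}
Neither $\sigma$ nor $\|x\|$ is known to the algorithm.
Arithmetic is exact, and an arithmetic operation, a comparison, a root of unity, a random number and a sample have unit cost.
All constants in $\O(\cdot)$ are absolute.

We use the following known facts.
If each of $\ell$ independent experiments succeeds with probability at least $4/5$, then by Hoeffding's inequality
\begin{equation}\label{eq:maj}
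\P\{\text{at most half of them succeed}\}\le e^{-\ell/6}.
\end{equation}
If $X_i$ are independent positive semidefinite matrices of order $n$, with $\|X_i\|\le\beta$ and $\sum_i\E X_i=\mu I$, then the matrix Chernoff bounds~\cite[Thm.~1.1]{Tropp} give, for $X=\sum_iX_i$ and $\lambda\ge\mu$,
\begin{equation}\label{eq:ch}
\P\{\|X\|\ge\lambda\}\le n\Bigl(\frac{e\mu}{\lambda}\Bigr)^{\lambda/\beta},\qquad
\P\Bigl\{\|X-\mu I\|\ge\frac\mu{10}\Bigr\}\le2ne^{-\mu/(300\beta)}.
\end{equation}
Finally, a matrix product whose three dimensions are $n,n,n^2$, in any order, can be computed in $\O(n^{2\gamma})$ operations with $\gamma=1.626$, see~\cite{LGU}.

\section{Basis enrichment methods}\label{sec:enr}
\subsection{Galerkin correction on a fixed sample}
For points $t_1,\ldots,t_m$ define the matrix $A$ by $(Ac)_i=m^{-1/2}Fc(t_i)$, and let $A_S$ consist of its columns with indices in $S$.
The vector $Ax$ is known after $m$ samples.
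The tail of $x$ may produce a few very large samples, which we discard as in robust regression~\cite{BJK}.
Let $T$ set to zero the $q$ entries of largest modulus, and put
\[
r(z)=T(Ax-Az).
\]
The \emph{Galerkin correction} on a set $S$ replaces $z$ by $z+(A^*r(z))_S$.
For $q=0$ this is one Richardson step for the reduced system $A_S^*A_Sz=A_S^*Ax$.

We call the sample \emph{admissible} for a set $U$ if, for every $z$ supported in $U$ and $c=x-z$,
\begin{equation}\label{eq:adm}
\max\Bigl\{\|(A^*r(z)-c)_U\|,\ \bigl|\,\|r(z)\|-\|c_U\|\,\bigr|\Bigr\}\le\frac14\|c_U\|+40\|x_{U^c}\|.
\end{equation}
Since~\eqref{eq:adm} holds for all such $z$ at once, an admissible sample can be reused as long as the iterates are supported in $U$.

\begin{theorem}\label{thm:gal}
Fix $x$ and a set $U$ with $|U|\le2k$. For a suitable $m=\O(k\log N)$ the following holds.
\begin{itemize}
\item[(a)] Independent uniform points, with $q=\lceil23\log N\rceil$, are admissible for $U$ with probability at least $1-N^{-22}$.
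\item[(b)] Let $m=m_1m_2$ with $m_1=\lfloor\sqrt{2k}\rfloor$, and let $u_1,\ldots,u_{m_1},v_1,\ldots,v_{m_2}$ be independent and uniform.
The points $u_a+v_b$, with $q=0$, are admissible for $U$ with probability at least $0.98$.
\end{itemize}
\end{theorem}
\begin{proof}
Put $w=x_{U^c}$ and take $m\ge1600qk$. We first derive~\eqref{eq:adm} from two conditions:
\begin{itemize}
\item[(i)] $\|A_U^*A_U-I\|\le1/10$;
\item[(ii)] $Aw=\omega+\omega'$, where $\|\omega\|\le10\|w\|$ and $\omega'$ is supported in a set $O$ with $|O|\le q$.
\end{itemize}
Write $Ac=y+\omega'$ with $y=Ac_U+\omega$, and let $H$ be the set of $q$ entries removed by $T$. Then
\[
r(z)-y=(Ac)_{O\setminus H}-y_{H\cup O},\qquad
\|(Ac)_{O\setminus H}\|\le\|(Ac)_{H\setminus O}\|=\|y_{H\setminus O}\|.
\]
Each entry of $Ac_U$ has modulus at most $\sqrt{2k/m}\,\|c_U\|$. Therefore
\[
\|r(z)-Ac_U\|\le2\|y_{H\cup O}\|+\|\omega\|\le2\sqrt{4qk/m}\,\|c_U\|+3\|\omega\|\le\tfrac1{10}\|c_U\|+30\|w\|.
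\]
By (i) we have $\|A_U\|\le1.05$ and $|\,\|Ac_U\|-\|c_U\|\,|\le\|c_U\|/10$, and~\eqref{eq:adm} follows.

To verify the conditions, let $\phi(t)=(\overline{\chi_\xi(t)})_{\xi\in U}$.
Then $mA_U^*A_U=\sum_i\phi(t_i)\phi(t_i)^*$, $\E\,\phi\phi^*=I$ and $\|\phi\|^2\le2k$.

In case (a), condition (i) fails with probability at most $2Ne^{-m/(600k)}\le N^{-23}$ by~\eqref{eq:ch}.
For (ii) assume $w\ne0$ and put $\Lambda^2=6m\|w\|^2/q$.
The sum $\sum_i\min\{1,|Fw(t_i)|^2/\Lambda^2\}$ has mean at most $q/6$.
By the scalar Chernoff bound it exceeds $q$ with probability at most $(e/6)^q\le N^{-23}$.
Otherwise at most $q$ values $|Fw(t_i)|$ exceed $\Lambda$, and the others form a vector $\omega$ with $\|\omega\|^2\le q\Lambda^2/m=6\|w\|^2$.

In case (b), $\E\|Aw\|^2=\|w\|^2$, so (ii) holds with probability at least $0.99$.
Let $M=\sum_a\phi(u_a)\phi(u_a)^*$. The first bound in~\eqref{eq:ch} gives
\[
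\P\{\|M\|\ge16k\}\le2k\bigl(e/(8\sqrt{2k})\bigr)^8<10^{-3}.
\]
We have $mA_U^*A_U=\sum_bD_bMD_b^*$, where $D_b=\mathrm{diag}\,\phi(v_b)$ is unitary.
For fixed $M$ the terms are independent, and their mean is the diagonal part of $M$, which is $m_1I$.
If $\|M\|<16k$, the second bound in~\eqref{eq:ch} shows that (i) fails with probability at most $2Ne^{-m/(4800k)}\le10^{-3}$.
\end{proof}

\subsection{Approximation of the residual}\label{sec:mom}
A \emph{residual approximation of order} $s\ge1$ is a randomized procedure which reads $\O(s\log N)$ values of a function $g=Fc$ and returns a vector $\tilde c$. It \emph{succeeds} if
\begin{equation}\label{eq:res}
\|c-\tilde c\|_\infty\le\|c\|/\sqrt s.
\end{equation}
We apply it to $g=f-Fz$, where $z$ is known, so one value of $g$ costs one sample.
Each call uses new random numbers.

The standard construction is the median of means, cf.~\cite{NSW}.
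The mean of $g\overline{\chi_\xi}$ over at least $10s$ pairwise independent uniform points is within $\|c\|/\sqrt{2s}$ of $c_\xi$ with probability at least $4/5$, by Chebyshev's inequality.
Take $\O(\log N)$ groups of $\lceil10s\rceil$ independent points, and form the medians of the real and imaginary parts of the means.
By~\eqref{eq:maj} and the union bound, \eqref{eq:res} holds with probability at least $1-N^{-22}$.
One FFT per group computes the means for all $\xi$.

\subsection{Enrichment with a decreasing threshold}
Alg.~\ref{alg:enr} halves a threshold at each step and adds to the basis the frequencies above it.
The order of the residual approximation is chosen from the estimated norm of the residual.
Only the positions of the large entries of $\tilde c$ are used.

\begin{algorithm}[t]
\caption{Basis enrichment}\label{alg:enr}
\begin{algorithmic}[1]
\REQUIRE Access to $f$, parameters $k$ and $R$, a sample from Theorem~\ref{thm:gal}.
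\ENSURE A set $S$ of at most $2k$ frequencies.
\STATE Set $z_0=0$, $S_0=\emptyset$, $\nu_0=2\|r(0)\|$, $J=\lceil\log(R\sqrt k)\rceil$.
\FOR{$j=0,\ldots,J-1$}
\STATE Set $\rho_j=2\|r(z_j)\|$, $\nu_{j+1}=\nu_j/2$, $s_j=0$, $S_{j+1}=S_j$.
\IF{$\rho_j>\nu_{j+1}$}
\STATE Set $s_j=16\rho_j^2/\nu_{j+1}^2$. If $s_0+\ldots+s_j>14000k$, return $S_j$.\label{l:b}
\STATE Compute the approximation $\tilde c$ of order $s_j$ for the residual $f-Fz_j$.
\STATE Set $S_{j+1}=S_j\cup\{\xi:|\tilde c_\xi|>\frac34\nu_{j+1}\}$. If $|S_{j+1}|>2k$, return $S_j$.\label{l:s}
\ENDIF
\STATE Set $z_{j+1}=z_j+(A^*r(z_j))_{S_{j+1}}$.
\ENDFOR
\RETURN $S_J$
\end{algorithmic}
\end{algorithm}

By line~\ref{l:b} the algorithm always reads $\O(k\log N)$ samples.
It makes at most $875k$ calls, since each has order at least $16$.
We have to show that this budget is not exhausted too early.
Put $\tau=\sigma/\sqrt k$ and $U=\{\xi:|x_\xi|>\tau\}$.
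For $x\ne0$, treating the $k$ largest entries separately, we obtain
\begin{equation}\label{eq:U}
\sum_\xi\min\{1,|x_\xi|^2/\tau^2\}\le2k,\qquad\text{hence}\qquad |U|\le2k,\quad\|x_{U^c}\|\le\sqrt2\,\sigma.
\end{equation}

\begin{theorem}\label{thm:enr}
If the sample is admissible for $U$ and all residual approximations succeed, then the set returned by Alg.~\ref{alg:enr} satisfies $\|x_{S^c}\|\le1000\sigma$.
\end{theorem}
\begin{proof}
Assume the contrary, so that in particular $x\ne0$.
Put $e_j=\|x-z_j\|$ and $b_j=\|x_{S_j^c}\|$.
The sets are nested and $z_j$ is supported in $S_j$, so $e_j\ge b_j>1000\sigma$ for every computed iterate.
If $S_j\subseteq U$, then~\eqref{eq:adm} applies to $c=x-z_j$.
By~\eqref{eq:U} its last term is at most $0.057e_j$, and $0.998e_j\le\|c_U\|\le e_j$. Hence
\begin{equation}\label{eq:step}
\|(A^*r(z_j)-c)_U\|\le e_j/3,\qquad e_j\le\rho_j\le3e_j.
\end{equation}
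We prove by induction that the algorithm computes $z_0,\ldots,z_J$, and that
\begin{equation}\label{eq:inv}
\{\xi:|x_\xi|>\nu_j\}\subseteq S_j\subseteq U,\qquad e_j\le b_j+e_{j-1}/3,
\end{equation}
where $e_{-1}=0$.
For $j=0$ this holds because $\nu_0=\rho_0\ge\|x\|$.
Suppose that it holds for all indices $i\le j$.
Then $b_i^2\le\sigma^2+k\nu_i^2$, and $b_i>1000\sigma$ gives
\begin{equation}\label{eq:nu}
\nu_i>4\tau.
\end{equation}

First we check the budget.
An entry $x_\xi$ contributes to $b_i$ only if $\nu_i\ge\max\{|x_\xi|,\tau\}$.
Summing a geometric series for each entry and using~\eqref{eq:U}, we get
\begin{equation}\label{eq:sum}
\sum_{i\le j}\frac{b_i^2}{\nu_i^2}\le\frac43\sum_\xi\frac{|x_\xi|^2}{\max\{|x_\xi|,\tau\}^2}\le\frac83k.
\end{equation}
By~\eqref{eq:inv}, $e_i/\nu_i\le b_i/\nu_i+\frac23e_{i-1}/\nu_{i-1}$ for $i\ge1$, and $e_0=b_0$.
The triangle inequality in $\ell_2$ now gives $\sum_{i\le j}e_i^2/\nu_i^2\le9\cdot\frac83k=24k$.
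By~\eqref{eq:step} we have $s_i\le576e_i^2/\nu_i^2$, so $s_0+\ldots+s_j\le13824k$.
The algorithm does not stop in line~\ref{l:b}.

Next we check the new basis. Outside $S_j$ the vector $c=x-z_j$ agrees with $x$.
If $\rho_j\le\nu_{j+1}$, all these entries are at most $e_j\le\nu_{j+1}$ in modulus, and nothing has to be added.
Otherwise $\|c-\tilde c\|_\infty\le e_j/\sqrt{s_j}\le\nu_{j+1}/4$.
Then $S_{j+1}$ contains every $\xi$ with $|x_\xi|>\nu_{j+1}$, and every new frequency has $|x_\xi|>\nu_{j+1}/2>\tau$ by~\eqref{eq:nu}.
Thus $S_{j+1}\subseteq U$, and the algorithm does not stop in line~\ref{l:s}.

The vector $x-z_{j+1}$ equals $c-A^*r(z_j)$ on $S_{j+1}$ and $x$ elsewhere.
By~\eqref{eq:step}, $e_{j+1}\le b_{j+1}+e_j/3$, which finishes the induction.
Now~\eqref{eq:nu} holds for $i=J$, whereas $\nu_J=2^{-J}\rho_0\le3\|x\|/(R\sqrt k)\le3\tau$. This is a contradiction.
\end{proof}

\begin{remark}
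Once the noise level is reached, Alg.~\ref{alg:enr} may add frequencies outside $U$, and nothing is claimed about its later iterates.
The basis stays good because it only grows. For this reason $\sigma$ need not be known.
\end{remark}

\subsection{Recovery from uniformly random samples}
Alg.~\ref{alg:full} solves the reduced problem in the final basis on a new sample, and then approximates the residual once more.

\begin{algorithm}[t]
\caption{Sparse Fourier transform}\label{alg:full}
\begin{algorithmic}[1]
\STATE Compute $S$ by Alg.~\ref{alg:enr}.
\STATE Draw a new sample from Theorem~\ref{thm:gal}. Starting from $z=0$, apply $J$ Galerkin corrections on $S$.
\STATE Compute the approximation $\tilde c$ of order $16\cdot(6\cdot10^4)^2k$ for the residual $f-Fz$.
\RETURN the vector $\tilde x$ that keeps the $5k$ largest entries of $z+\tilde c$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main1}
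For every $G$, $k$, $R$ and $x$, Alg.~\ref{alg:full} with the samples of Theorem~\ref{thm:gal}(a) and Section~\ref{sec:mom} satisfies~\eqref{eq:goal} with probability at least $1-N^{-10}$.
It reads $f$ at $\O(k\log N)$ independent uniform points, which can be drawn in advance, and takes $\O(N\log^2N\log(kR))$ operations.
\end{theorem}
\begin{proof}
Suppose that the first sample is admissible for $U$, the second is admissible for $S$, and all residual approximations succeed.
By~\eqref{eq:adm} and Theorem~\ref{thm:enr}, the vector $z$ in line~2 satisfies
\[
\|(x-z)_S\|\le4^{-J}\|x\|+\tfrac43\cdot40\|x_{S^c}\|,\qquad
\|x-z\|\le\sigma+55\|x_{S^c}\|\le6\cdot10^4\sigma.
\]
By~\eqref{eq:res}, $\|x-(z+\tilde c)\|_\infty\le\tau/4$, which covers the entries that are kept.
At most $5k$ entries of $x$ exceed $\tau/2$ in modulus, so at most $5k$ entries of $z+\tilde c$ exceed $3\tau/4$.
A discarded entry therefore has $|x_\xi|\le\tau$, and~\eqref{eq:goal} follows.

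We assumed at most $878k\le N^{11}$ events.
Conditionally on the past, each fails with probability at most $N^{-22}$, since $U$ is deterministic and $S$ is independent of the second sample.
All points can be taken in turn from one list of $\O(k\log N)$ independent uniform points, because the unused part of the list is independent of the past.
Each of the $\O(J)$ steps is dominated by $\O(\log N)$ FFTs on $G$.
\end{proof}

\begin{remark}\label{rem:l2}
The $\ell_2/\ell_2$ guarantee follows as in~\cite{PW}.
For $0<\eps\le1$ and $2k/\eps\le N$, run the algorithm with $\lceil k/\eps\rceil$ in place of $k$, so that $\|x-\tilde x\|_\infty\le\eta=\sigma\sqrt{\eps/k}$.
Let $I$ index the $k$ largest entries of $x$, and $H$ the $2k$ largest entries of $\tilde x$.
For $\xi\in I\setminus H$ and $\zeta\in H\setminus I$ we have $|x_\xi|\le|x_\zeta|+2\eta$, so $|x_\xi|^2\le2|x_\zeta|^2+8\eta^2$.
Since $|H\setminus I|\ge2|I\setminus H|$, it follows that
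\[
\|x-\tilde x_H\|^2\le2k\eta^2+\sigma_k(x)^2+\|x_{I\setminus H}\|^2-\|x_{H\setminus I}\|^2\le\sigma_k(x)^2+10\eps\sigma^2 .
\]
The number of samples is $\O(\eps^{-1}k\log N)$.
\end{remark}

\begin{remark}
Apart from the operation count, Theorem~\ref{thm:main1} uses only that the characters are orthonormal and bounded.
For any $N$ orthonormal functions bounded by $K$ on a probability space, the same proof gives~\eqref{eq:goal} from $\O(K^2k\log N)$ samples.
One multiplies $m$ and the group sizes by $K^2$.
\end{remark}

\section{Residual approximation in sublinear time}\label{sec:fast}
We now locate the large entries of the residual without visiting all $N$ frequencies.
As in~\cite{GL,KM,AGS,PV}, we keep a short list of frequency prefixes and extend it mode by mode.
The new ingredient is a test for prefixes that needs only $\O(s)$ samples for an arbitrary residual, and can be applied to the whole list in subquadratic time.

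\subsection{Blocks and fast products}\label{sec:block}
A \emph{block} of size $B$ in a finite abelian group is the family of points $u_a+v_b$, $a,b=1,\ldots,\sqrt B$, where all $u_a$ and $v_b$ are independent and uniform.
Its points are uniform and pairwise independent.
For a list of $L$ characters $\alpha$ consider the two maps
\[
(y_{ab})\mapsto\Bigl(\sum_{a,b}\overline{\alpha(u_a)}\,y_{ab}\,\overline{\alpha(v_b)}\Bigr)_\alpha,\qquad
(c_\alpha)\mapsto\Bigl(\sum_\alpha\alpha(u_a)\,c_\alpha\,\alpha(v_b)\Bigr)_{a,b}.
\]
They compute empirical Fourier coefficients and the values of a sparse polynomial on the block.
The first is a product of an $L\times\sqrt B$ and a $\sqrt B\times\sqrt B$ matrix, followed by $L$ scalar products.
The second is a product of a $\sqrt B\times L$ and an $L\times\sqrt B$ matrix.
This use of rectangular multiplication follows N\"usken and Ziegler~\cite{NZ}.
Our groups have at most $d$ cyclic factors, so the matrices are formed in $\O(dL\sqrt B)$ operations.
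Splitting the list into $\lceil L/B\rceil$ parts, we compute either map in
\begin{equation}\label{eq:cost}
\O\bigl((L+B)B^{\gamma-1}\log N\bigr)
\end{equation}
operations.
The lower bound of~\cite{BKM} concerns arbitrary point sets and does not apply to blocks.

The norm of a function cannot be estimated from few samples, and we use a truncated substitute.
Let $\psi$ be a function on the group and $\theta>0$.
Put $\Lambda_\theta=0$ if $\P\{\psi\ne0\}\le\theta$.
Otherwise let $\Lambda_\theta>0$ solve $\E\min\{1,|\psi|^2/\Lambda_\theta^2\}=\theta$.
In both cases
\begin{equation}\label{eq:sc1}
\P\{|\psi|>\Lambda\}\le\theta,\qquad\E|\psi|^2\one_{|\psi|\le\Lambda}\le\theta\Lambda^2\qquad\text{for all }\Lambda\ge\Lambda_\theta.
\end{equation}
For a block $h_1,\ldots,h_B$ write $[\psi]=(\sum_i|\psi(h_i)|^2)^{1/2}$.
If $\Lambda_\theta>0$, the sum $\sum_i\min\{1,|\psi(h_i)|^2/\Lambda_\theta^2\}$ has mean $B\theta$ and variance at most $B\theta$.
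Chebyshev's inequality gives
\begin{equation}\label{eq:sc2}
\P\{[\psi]<\Lambda_\theta\}\le1/60\qquad\text{if }B\theta=64.
\end{equation}

\subsection{Test on one block}
Let $\psi$ be a function on a finite abelian group $Q$.
We say that a block \emph{detects} a character $\alpha$ of $Q$ in $\psi$ if
\[
\Bigl|\sum_i\psi(h_i)\overline{\alpha(h_i)}\Bigr|>200\,[\psi].
\]
In the rest of this section $\eps=10^{-4}$.

\begin{theorem}\label{thm:block}
Consider a random block of size $B$.
\begin{itemize}
\item[(a)] At most $B$ characters are detected with probability greater than $1/10$.
\item[(b)] Let $a=|\hat\psi(\alpha)|>0$ and $\psi=\psi_0+\psi_1$, where $\E|\psi_0|^2\le\eps^2a^2B$ and $\E|\psi_1|\le\eps a$.
Then $\alpha$ is detected with probability at least $9/10$.
\end{itemize}
\end{theorem}
\begin{proof}
(a) Put $\theta=64/B$, $\Lambda=\Lambda_\theta$ and $\psi_0=\psi\one_{|\psi|\le\Lambda}$.
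By~\eqref{eq:sc1}, $\E|\psi_0|^2\le64\Lambda^2/B$.
By Parseval's identity, at most $B$ characters have $B|\hat\psi_0(\alpha)|>8\Lambda$.
Take any other $\alpha$.
The sum $\sum_i\psi_0(h_i)\overline{\alpha(h_i)}$ has variance at most $64\Lambda^2$, so its modulus is at most $72\Lambda$, except with probability $1/64$.
The number of points with $|\psi(h_i)|>\Lambda$ has mean at most $64$, so it is at most $64^2$, except with probability $1/64$.
These points then contribute at most $64[\psi]$, by the Cauchy--Schwarz inequality.
Together with~\eqref{eq:sc2}, this bounds the whole sum by $136[\psi]$ with probability greater than $9/10$.

(b) Let $Y=|\sum_i\psi(h_i)\overline{\alpha(h_i)}-B\hat\psi(\alpha)|+200[\psi]$.
Estimating $\psi_0$ by its second moment and $\psi_1$ by its first moment, we get
\[
\E Y\le(\eps+2\eps)aB+200(\eps+\eps)aB<aB/10.
\]
Hence $Y<aB$ with probability at least $9/10$, and this inequality implies detection.
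\end{proof}

\subsection{Test for a group of modes}
For $1\le l\le d$ and $2\le n\le n_l$ consider the group
\begin{equation}\label{eq:Q}
Q=\Z_{n_1}\times\ldots\times\Z_{n_{l-1}}\times\Z_n .
\end{equation}
Let $\iota:Q\to G$ read the last coordinate as an integer in $\{0,\ldots,n-1\}$ and append zeros.
The \emph{prefix} of a frequency $\xi$ is the character of $Q$ with frequency $(\xi_1,\ldots,\xi_{l-1},\eta)$, where $\eta=\lfloor n\xi_l/n_l+1/2\rfloor\bmod n$.

For a function $g_0$ on $G$ and $y\in G$ define the \emph{slice} $\psi_y(h)=g_0(y+\iota h)$, $h\in Q$.
If $\alpha$ is the prefix of $\xi$, then $\vartheta=\xi_l/n_l-\eta/n$ is within $1/(2n)$ of an integer, and
\begin{equation}\label{eq:pre}
\E_y|\hat\psi_y(\alpha)|\ge\bigl|\E_y\hat\psi_y(\alpha)\overline{\chi_\xi(y)}\bigr|
=|\hat g_0(\xi)|\,\Bigl|\frac1n\sum_{h=0}^{n-1}e^{2\pi\mathrm i\vartheta h}\Bigr|\ge\frac2\pi|\hat g_0(\xi)|.
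\end{equation}

The left--hand side may come from many slices with a weak coefficient or from few slices with a strong one.
Spending $s$ samples on each intermediate case would cost a factor $\log s$.
Alg.~\ref{alg:trial} avoids this by looking at one value in a slice before it decides how many more to read.
We assume that $s$ is a power of four and
\begin{equation}\label{eq:norm}
|g_0|\le s,\qquad\E|g_0|^2\le s.
\end{equation}
The block size $B$ runs over the powers of four with $1\le B\le B_*=16s/\eps^2$. Put
\[
\mu_B=2\cdot4^9\sqrt{s/B},\qquad\ell_B=\lceil C\log(2B_*/B)\rceil,\qquad W_0=\sum_B\mu_B\ell_BB^{\gamma-1},
\]
where the absolute constant $C$ is so large that $\sum_B\mu_Be^{-\ell_B/6}\le1/20$.
Since $\gamma>3/2$, the following sums are dominated by their last terms:
\begin{equation}\label{eq:geo}
W_0=\O(s^{\gamma-1}),\qquad\sum_B\mu_BB=\O(s).
\end{equation}

\begin{algorithm}[t]
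\caption{One trial for the characters of $Q$}\label{alg:trial}
\begin{algorithmic}[1]
\STATE Draw a block $(t_i)$ of size $4^9s$ in $G$, and read the values $g_0(t_i)$.
\STATE Draw independent uniform $h_i\in Q$, and set $y_i=t_i-\iota h_i$.
\STATE Select each pair $(i,B)$ independently with probability $\min\bigl\{1,(1+|g_0(t_i)|^2/s)/\sqrt{sB}\bigr\}$.
\STATE If the sum $W$ of $\ell_BB^{\gamma-1}$ over the selected pairs exceeds $10W_0$, accept nothing and stop.\label{l:ab}
\STATE For each selected pair draw $\ell_B$ independent blocks of size $B$ in $Q$.
\STATE Accept $\alpha$ if, for some selected pair $(i,B)$, more than half of its blocks detect $\alpha$ in $\psi_{y_i}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:trial}
Under~\eqref{eq:norm}, Alg.~\ref{alg:trial} reads $\O(s)$ values of $g_0$ and has the following properties.
\begin{itemize}
\item[(a)] A character with $\E_y|\hat\psi_y(\alpha)|\ge1$ is accepted with probability at least $4/5$.
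\item[(b)] At most $C_0s$ characters are accepted with probability greater than $1/10$, where $C_0$ is an absolute constant.
\end{itemize}
\end{theorem}
\begin{proof}
The number of values read is at most $4^9s+10W_0B_*^{2-\gamma}=\O(s)$.
By~\eqref{eq:norm}, the expected number of selected pairs of size $B$ is at most $\mu_B$.
Hence $\E W\le W_0$, and line~\ref{l:ab} stops the trial with probability at most $1/10$.
It remains to analyse the trial without this line, with $9/10$ in place of $4/5$ in (a).

(a) For $y\in G$ put $a=a(y)=|\hat\psi_y(\alpha)|$ and $V=V(y)=\E_h|\psi_y(h)|^2$.
Call $y$ \emph{useful} if $a>\frac12\sqrt{V/s}$.
Since $\E_yV\le s$, the other points contribute at most $1/2$ to $\E_ya$, and
\begin{equation}\label{eq:use}
\E_y\,a\,\one_{y\text{ useful}}\ge1/2.
\end{equation}
Fix a useful $y$ and write $\psi=\psi_y$.
Let $\lambda\ge0$ be the smallest number with $\E|\psi|\one_{|\psi|>\lambda}\le\eps a$, and put $V_0=\E|\psi|^2\one_{|\psi|\le\lambda}$.
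The function $\psi$ takes finitely many values and $\E|\psi|\ge a$, so
\[
\E|\psi|\one_{|\psi|\ge\lambda}>\eps a,\qquad(1-\eps)^2a^2\le V_0\le V<4sa^2.
\]
Let $B(y)$ be the power of four in the interval $[V_0/(\eps a)^2,\,4V_0/(\eps a)^2)$. Then $1\le B(y)\le B_*$.
By Theorem~\ref{thm:block}(b), a block of this size detects $\alpha$ in $\psi$ with probability at least $9/10$.
By Markov's inequality, more than half of the $\ell_{B(y)}$ blocks do so with probability at least $4/5$.

The pair $(y_i,h_i)$ is uniform in $G\times Q$, and $g_0(t_i)=\psi_{y_i}(h_i)$.
Given $y_i=y$, the pair $(i,B)$ with $B=B(y)$ is therefore selected with probability
\[
p(y)=\E_h\min\Bigl\{1,\frac{1+|\psi(h)|^2/s}{\sqrt{sB}}\Bigr\}.
\]
We claim that $p(y)\ge\eps a/s$.
If $1+\lambda^2/s\ge\sqrt{sB}$, then $p(y)\ge\P\{|\psi|\ge\lambda\}\ge\eps a/s$, because $|\psi|\le s$.
Otherwise the minimum equals its second argument where $|\psi|\le\lambda$, and is at least $1/\sqrt{sB}$ elsewhere. In this case
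\[
p(y)\ge\frac{1+V_0/s}{\sqrt{sB}}\ge\frac{2\sqrt{V_0}}{s\sqrt B}\ge\frac{\eps a}s.
\]

Let $\mathcal E_i$ be the event that $y_i$ is useful, the pair $(i,B(y_i))$ is selected, and more than half of its blocks detect $\alpha$.
By~\eqref{eq:use}, $\P(\mathcal E_i)\ge0.4\eps/s$.
This event depends only on $t_i$ and on random numbers drawn for the index $i$, so the events are pairwise independent.
The expected number of them that occur is at least $0.4\eps\cdot4^9>10$.
By Chebyshev's inequality, none occurs with probability at most $1/10$.

(b) Call $\alpha$ \emph{exceptional} for $(i,B)$ if a block of size $B$ detects it in $\psi_{y_i}$ with probability greater than $1/10$.
Let $p_\alpha$ be the probability that $\alpha$ is exceptional for some selected pair.
Theorem~\ref{thm:block}(a) and~\eqref{eq:geo} give $\sum_\alpha p_\alpha\le\sum_B\mu_BB=\O(s)$.
By~\eqref{eq:maj}, $\alpha$ is accepted with probability at most
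\[
p_\alpha+\sum_B\mu_Be^{-\ell_B/6}\le p_\alpha+1/20 .
\]
Only $\O(s)$ characters have $p_\alpha>1/20$.
\end{proof}

Let us count the operations when $g_0$ is a pointwise function of $f-Fz$, and $z$ has at most $2k$ nonzero entries.
For $u,v\in Q$, the point $\iota(u+v)$ equals $\iota u+\iota v$, possibly with $n$ subtracted from the $l$-th coordinate.
The values of $Fz$ on a block of a slice are thus obtained from two products of Section~\ref{sec:block} in $G$.
One more product, in $Q$, tests a list of $L$ characters.
Summing~\eqref{eq:cost} over the blocks and using $W\le10W_0$, we find that one trial costs
\begin{equation}\label{eq:tcost}
\O\bigl((L+k+s)s^{\gamma-1}\log N\bigr)
\end{equation}
operations.

\subsection{Sweep over the modes}
Arrange the groups~\eqref{eq:Q} in a chain.
Start with the trivial group, and for $l=1,\ldots,d$ let $n$ run over the numbers $2,4,8,\ldots$ smaller than $n_l$, followed by $n_l$ itself.
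The chain has at most $2\log N$ links and ends with $G$, where the prefix of $\xi$ is $\chi_\xi$.

A prefix has at most four possible successors along one link.
Indeed, when a new mode is opened there are two.
When $n$ is replaced by $n'\le2n$, the new component $\eta'/n'$ lies within $1/(2n)+1/(2n')\le3/(2n')$ of $\eta/n$ modulo one.
We pass several links at once, trading time for samples as is done for heavy hitters in data streams~\cite{CH}.

\begin{theorem}\label{thm:sweep}
Let $z$ have at most $2k$ nonzero entries, and let $s=\O(k)$.
There is a residual approximation of order $s$ for $g=f-Fz$ which fails with probability at most $10^{-5}/k$, returns $\O(s)$ nonzero entries, and takes $\O(k^{1.63}\log^3N)$ operations.
\end{theorem}
\begin{proof}
Let $c=x-z$.
After increasing $s$ by a constant factor, it suffices to reach the error $65\|c\|/\sqrt s$ with $s$ a power of four.
Put $D=2k\log N$ and $p=\lceil10^{-3}\log D\rceil$.
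Let $\ell=\O(\log D)$ be odd, with a sufficiently large constant.

\emph{Scaling.}
Let $\Lambda$ be the median of $[g]$ over $\ell$ independent blocks of size $64s$ in $G$.
By~\eqref{eq:sc2} with $\theta=1/s$ and by Markov's inequality, each value lies in $[\Lambda_\theta,32\sqrt s\|c\|]$ with probability greater than $4/5$.
Hence so does $\Lambda$, except with probability $e^{-\ell/6}$.
Put $g_0=(s/\Lambda)\,g\one_{|g|\le\Lambda}$, or $g_0=0$ if $\Lambda=0$.
By~\eqref{eq:sc1} this function satisfies~\eqref{eq:norm}, and $\E|g|\one_{|g|>\Lambda}\le\|c\|/\sqrt s$ by the Cauchy--Schwarz inequality. Consequently
\begin{equation}\label{eq:light}
|\hat g_0(\xi)|<2\quad\Longrightarrow\quad|c_\xi|\le\frac{2\Lambda}s+\frac{\|c\|}{\sqrt s}\le\frac{65\|c\|}{\sqrt s}.
\end{equation}

\emph{Sweep.}
Start with the list consisting of the character of the trivial group.
Advance $p$ links along the chain, or to its end, and replace the list by all possible successors of its elements.
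Run $\ell$ independent trials, and keep the candidates accepted in more than half of them.
If more than $C_0s$ remain, return zero. Repeat until $G$ is reached.

At each stage there are at most $4^pC_0s$ candidates, and they are independent of the new trials.
Suppose that the majority vote keeps every candidate whose acceptance probability is at least $4/5$, and drops every candidate for which it is at most $1/10$.
Then the list never overflows, by Theorem~\ref{thm:trial}(b).
By~\eqref{eq:pre}, Theorem~\ref{thm:trial}(a) and induction, it always contains the prefixes of all $\xi$ with $|\hat g_0(\xi)|\ge2$.

\emph{Estimation.}
For $\xi$ in the final list, compute $\tilde c_\xi$ as the median of means of $g\overline{\chi_\xi}$ over $\ell$ new blocks of size $16s$.
As in Section~\ref{sec:mom}, its error is at most $\|c\|/\sqrt s$, except with probability $e^{-\ell/6}$.
Set the other entries to zero. They are covered by~\eqref{eq:light}.

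We relied on $D^{\O(1)}$ events, each failing with probability at most $e^{-\ell/6}$ by~\eqref{eq:maj}.
The total is at most $10^{-5}/k$ for a suitable $\ell$.
The number of trials is at most $\ell\lceil2\log N/p\rceil=\O(\log N)$, because $\ell=\O(p)$ and $\ell=\O(\log N)$.
Thus $\O(s\log N)$ samples are read.
Finally, $4^p\le4D^{0.002}$, and by~\eqref{eq:cost} and~\eqref{eq:tcost} the cost is $\O(D^{0.002}k^\gamma\log^2N)=\O(k^{1.63}\log^3N)$.
\end{proof}

\begin{theorem}\label{thm:main2}
For every $G$, $k$, $R$ and $x$, Alg.~\ref{alg:full} with the samples of Theorems~\ref{thm:gal}(b) and~\ref{thm:sweep} satisfies~\eqref{eq:goal} with probability at least $9/10$.
It reads $\O(k\log N)$ adaptively chosen samples and takes $\O(k^{1.63}\log^3N\log(kR))$ operations.
\end{theorem}
\begin{proof}
Each of the two Galerkin samples fails with probability at most $0.02$.
There are at most $876k$ residual approximations, which together fail with probability less than $0.01$.
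If nothing fails, the first paragraph of the proof of Theorem~\ref{thm:main1} gives~\eqref{eq:goal}.
The orders of all calls sum to $\O(k)$, which bounds the number of samples.

All coefficient vectors have $\O(k)$ nonzero entries and are stored as lists.
The sample of Theorem~\ref{thm:gal}(b) is covered by $\O(\log N)$ blocks of size at most $2k$, so by~\eqref{eq:cost} a Galerkin correction costs $\O(k^\gamma\log^2N)$ operations.
There are at most $2J$ corrections and $J+1$ residual approximations.
\end{proof}

\begin{remark}
Remark~\ref{rem:l2} applies to this algorithm as well.
With classical matrix multiplication, i.e.\ $\gamma=2$, the same proof gives the exponent $2.002$ in place of $1.63$.
This is still below the cubic cost of~\cite{BKM} for noisy signals.
\end{remark}

\section{Lower bound on the number of samples}\label{sec:low}
Following~\cite{PW,HIKP}, we view each sample as one use of a Gaussian channel.
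The loss of $\log\log N$ in~\cite{HIKP} comes from the peaks of a sparse polynomial, which an adaptive algorithm might find.
Since the tail is arbitrary, we can cut these peaks off and count the change as noise.

\begin{theorem}\label{thm:low}
Let $K\ge1$ and $k\le N/64$.
Suppose that a randomized, possibly adaptive algorithm on $G$ reads at most $m$ samples, and for every $x$ returns with probability at least $2/3$ a vector $\tilde x$ such that
\[
\|x-\tilde x\|\le K\sigma_k(x)+\|x\|/10 .
\]
Then $m\ge c_Kk\log(N/k)$, where $c_K>0$ depends only on $K$.
\end{theorem}
\begin{proof}
By~\cite[Lemma~10.12]{FR}, there is a family $\mathcal I$ of at least $(N/4k)^{k/2}$ sets of $k$ frequencies, any two of which share fewer than $k/2$ elements.
For random signs, $\E|\sum_{\xi\in I}\pm\chi_\xi(t)|^4\le3k^2$.
For each $I\in\mathcal I$ we can therefore fix a vector $x^I$ with entries $\pm1$ on $I$ and zero elsewhere, such that $\E_t|Fx^I(t)|^4\le3k^2$.
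Distinct vectors $x^I$ are at distance at least $\sqrt k$.

Put $M=100K$.
Let $f_I$ equal $Fx^I$ where $|Fx^I|\le M\sqrt k$, and zero elsewhere. Then $\E_t|f_I-Fx^I|^2\le3k/M^2$.
The input is $f=Fx=f_I+\omega$, where the values $\omega(t)$ are independent centred complex Gaussians of variance $k/M^2$.
With probability at least $8/9$ we have $\E_t|\omega(t)|^2\le9k/M^2$, and then $\sigma_k(x)\le\|x-x^I\|\le5\sqrt k/M$.
If the algorithm also succeeds, then
\[
\|\tilde x-x^I\|\le(K+1.1)\frac{5\sqrt k}M+\frac{\sqrt k}{10}<\frac{\sqrt k}2 .
\]
So every $I$ is identified from the output with probability at least $1/2$.

We may assume that $m\le N$ and that the algorithm reads exactly $m$ distinct points.
Fix its random numbers, and let $\varphi$ be the density of $\omega(t)$.
The answers $y_1,\ldots,y_m$ have the joint density $\prod_j\varphi(y_j-f_I(t_j))$, where $t_j$ is a function of $y_1,\ldots,y_{j-1}$.
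For every $I$ this density is at most $\prod_j\Phi(y_j)$, where $\Phi(y)=\sup_{|a|\le M\sqrt k}\varphi(y-a)$.
By scaling, $Z=\int_\C\Phi$ depends only on $M$, and $1<Z<\infty$.
The sets of answers that lead to different $I$ are disjoint, so the probabilities of correct identification sum to at most $Z^m$.
Averaging over the random numbers gives $|\mathcal I|/2\le Z^m$. Hence
\[
m\log Z\ge\frac k2\Bigl(\log\frac Nk-2\Bigr)-1\ge\frac k6\log\frac Nk.\qedhere
\]
\end{proof}

\begin{remark}
By Remark~\ref{rem:l2} with $\eps=1$, the guarantee~\eqref{eq:goal} with $R\ge40$ implies the hypothesis of Theorem~\ref{thm:low} with $K=4$.
For fixed $\delta>0$, large $N$ and $k\le N^{1-\delta}$, the sample complexity of the problem is therefore $\Theta(k\log N)$ on every finite abelian group, with or without adaptivity.
\end{remark}

\section{Conclusion and future work}
We have used the sampled residual to enrich a Fourier basis, and a Galerkin correction on a fixed sample to find the coefficients.
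By~\eqref{eq:sum}, each significant coefficient then costs $\O(\log N)$ samples over the whole run.
This determines the sample complexity of the sparse Fourier transform in any dimension for $k\le N^{1-\delta}$.
The same number of samples is compatible with subquadratic time under arbitrary noise.
To our knowledge, neither the sample bound nor the subquadratic time was available before with constants independent of the grid.

Three questions remain.
First, for $k=N^{1-o(1)}$ there is a gap between $k\log N$ and $k\log(N/k)$.
Second, the fast method is adaptive and has constant success probability, while the nonadaptive one needs time nearly linear in $N$.
We do not know whether one method can have all these advantages.
Third, the exponent $1.63$ comes from rectangular matrix multiplication, and the products of Section~\ref{sec:block} cannot bring it below $3/2$.
Nearly linear time in $k$, which is known for fixed $d$, needs a different evaluation scheme.

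The results are theoretical: the constants are large, and the methods have not been tested numerically.

\end{document}
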